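# Strichartz estimates below $L^4$ and critical nonlinear Schrödinger equations on compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove scale-invariant Strichartz estimates with an exponent $p<4$ on compact symmetric spaces of rank at least two and dimension at least three. On these spaces every algebraic NLS is then locally well-posed at the critical regularity. We also prove large-data global well-posedness for the defocusing energy-critical NLS on $\mathbb S^2\times\mathbb S^2$, $\mathbb S^3\times\mathbb T$, $\mathbb S^2\times\mathbb T^2$ and $\mathbb S^2\times\mathbb T$.

## 1. Introduction

Let $M$ be a compact Riemannian symmetric space of dimension $d$ and rank $r$. It has a finite cover $M_0\times T$, with $M_0$ simply connected and $T$ a flat torus. We assume throughout that $T$ is a product of circles, which is automatic if $\dim T\le1$. The radii of all factors are arbitrary. Examples are products of spheres and circles, compact semisimple Lie groups, and Grassmannians.

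For an integer $\ell\ge1$, consider
$$i\partial_tu+\Delta u=\pm|u|^{2\ell}u,\qquad s_c=\frac d2-\frac1\ell. \tag{NLS}$$
The scale-invariant Strichartz estimate, for $f$ of frequency at most $N$, is
$$\|e^{it\Delta}f\|_{L^p([0,1]\times M)}\lesssim N^{\frac d2-\frac{d+2}p}\|f\|_2. \tag{1}$$

### Previous results

On rectangular tori, (1) holds for $p>2+4/d$ by Bourgain–Demeter [BD] and Killip–Vişan [KV]. On spheres it holds for $p>4$ [BGT1, H], except on $\mathbb S^2$, where Huang–Sogge [HuS] found the threshold $14/3$. On general compact symmetric spaces Zhang [Z1] proved it for $p\ge2+8/r$. His improvements for special families, surveyed in [Z2], stay above $2+4/r$.

Critical well-posedness of the cubic equation was known on tori and on certain products without $\mathbb S^2$ factors [Z1, Z2, DZZ]. The low-dimensional products were open:

| Cubic NLS on | Best previous range | This paper |
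|---|---|---|
| $\mathbb S^2\times\mathbb T$ | $s>3/4$ [BGT2] | $s\ge1/2$ |
| $\mathbb S^3\times\mathbb T$ | $s>1$ (see [Z2]) | $s\ge1$ |
| $\mathbb S^2\times\mathbb T^2$ | $s>5/4$ [Z2] | $s\ge1$ |
| $\mathbb S^2\times\mathbb S^2$ | $s\ge3/2$ (see [Z2]) | $s\ge1$ |

The last three equations are energy-critical. They are singled out as open problems by Deng–Zhang–Zhao [DZZ], who treat small data on $\mathbb R\times\mathbb S^3$. For compact manifolds of dimension three or four, large-data energy-critical results were known on tori [IP, Y] and on $\mathbb S^3$ [PTW]. For the quintic equation on $\mathbb S^2\times\mathbb T$, global existence was known for small data [HS].

### New results

**Theorem 1.**

(a) Estimate (1) holds for every $p>2+4/r$.

(b) It holds for some $p<4$ if and only if $r\ge2$ and $d\ge3$.

(c) If $r\ge2$ and $d\ge3$, there is $\delta>0$ such that, for $f_j$ of dyadic frequencies $N_1\ge N_2$,
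$$\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L^2([0,1]\times M)}\lesssim\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)^\delta N_2^{\frac d2-1}\|f_1\|_2\|f_2\|_2.$$

**Theorem 2.** If $r\ge2$ and $d\ge3$, then for every $\ell\ge1$ and either sign, (NLS) is locally well-posed in $H^s(M)$ for all $s\ge s_c$. Solutions are unique in $C_tH^{s_c}\cap X^{s_c}$ (see §6) and depend locally Lipschitz continuously on the data.

**Theorem 3.** Let $r\ge2$ and $(d,\ell)=(4,1)$ or $(3,2)$. Then the defocusing equation (NLS) is globally well-posed for all data in $H^1(M)$.

Rank two requires a new estimate for periodic Schrödinger waves restricted to a circle. Write $e(x)=e^{2\pi ix}$.

**Theorem 4.** For every $\beta>0$ there is $p<4$ such that
$$F(t,y)=\sum_{|m|,|n|\le N}a_{mn}\,e\big((m^2+\beta n^2)t+ny\big)$$
satisfies $\|F\|_{L^p([0,1]^2)}\lesssim N^{1-3/p}\|a\|_{\ell^2}$.

For $\beta=1$, Zhang [Z2] conjectures this for all $p>3$ and proves it for $p>4$. We do not determine the optimal exponents in Theorems 1 and 4.

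### Method

Highest weight vectors transfer estimates from $\mathbb T^r$ to $M$ without loss (§3). Huang and Sogge [HuS] use a reduction to the circle in rank one, by different means. The transference settles $r\ge3$.

In rank two we show that a near-extremizer at $p=4$ concentrates over a single point of $M_0$ (§5). This contradicts Theorem 4. We prove that theorem in §4, using quadratic characters and an uncertainty principle for a nonlinear phase. The nonlinear results are in §6.

## 2. Preliminaries

We may assume $M=M_0\times T$, since data lift to the cover and solutions descend by uniqueness. Put $r_1=\dim T$ and $r_0=r-r_1$.

Write $M=G/K$, where $G=G_0\times T$, $G_0$ is compact and simply connected, and $K\subset G_0$ is connected. Let $o$ be the base point and $\mathfrak g=\mathfrak k\oplus\mathfrak p$, with $\mathfrak p=\mathfrak p_0\oplus\mathbb R^{r_1}$. Fix a maximal abelian $\mathfrak a\subset\mathfrak p$, and let $\mathsf A=\exp(\mathfrak a)o$ be the corresponding flat. For $X\in\mathfrak p$, let $X^\perp$ be its component in $\mathfrak a^\perp\subset\mathfrak p_0$.

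Let $\Sigma^+$ be the positive restricted roots, $m_\alpha$ their multiplicities, $\varrho=\frac12\sum m_\alpha\alpha$, and $W$ the Weyl group. Then $\sum m_\alpha=d-r$. Until §6, invariant measures on compact spaces have mass one.

We use the following standard facts; see [He2, Ch. IV §6, Ch. V §4], [Cl] and [Z1, §2].

**(F1)** Let $\Gamma=\mathbb Z_{\ge0}^{r_0}\times\mathbb Z^{r_1}$, embedded in $\mathfrak a$ through the fundamental spherical weights and the dual lattice of $T$. Then $L^2(M)=\bigoplus_{\mu\in\Gamma}V_\mu$, with inequivalent irreducible $V_\mu$ of dimension $d_\mu$. On $V_\mu$,
$$-\Delta=E(\mu):=|\mu+\varrho|^2-|\varrho|^2.$$
The *spectrum* of $f$ is the set of $\mu$ whose projection $\Pi_\mu f$ is nonzero. Products from $V_\mu V_\nu$ have spectrum in $\mu+O(|\nu|)$.

**(F2)** A highest weight vector of $V_\mu$ is $\zeta^\mu=\prod_i\zeta_i^{\mu_i}$. The $\zeta_i$ are real-analytic, and
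$$|\zeta_i|\le1=\zeta_i(o),\qquad d\zeta^\mu(o)=i\langle\mu,\cdot\rangle,\qquad \zeta^\mu(e^Hx)=e^{i\langle\mu,H\rangle}\zeta^\mu(x)\quad(H\in\mathfrak a).$$
The kernel of $\Pi_\mu$ at $(x,go)$ is $d_\mu\int_K\zeta^\mu(k^{-1}g^{-1}x)\,dk$.

**(F3)** The dimension $d_\mu$ is a polynomial in $\mu$, and
$$d_\mu\asymp\prod_{\alpha\in\Sigma^+}(1+\langle\mu,\alpha\rangle)^{m_\alpha},\qquad\|\zeta^\mu\|_2^2\asymp d_\mu^{-1/2}.$$
For the second formula, $(d_\mu\|\zeta^\mu\|_2^2)^{-1}$ is Harish-Chandra's $c$-function at $\mu+\varrho$. Apply the Gindikin–Karpelevich formula and Stirling's formula.

**(F4)** On each irreducible factor, $E$ is a constant multiple of a rational quadratic polynomial. Diagonalizing over $\mathbb Q$ gives
$$E(\mu)+|\varrho|^2=\sum_i\beta_in_i^2,\qquad\beta_i>0,$$
where $\mu\mapsto n$ is an injective affine map $\mathbb Z^r\to\mathbb Z^r$ preserving the flat coordinates.

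Smooth spectral cutoffs to frequency $\lesssim N$ have kernels bounded by
$$C_AN^d(1+N\operatorname{dist}(x,x'))^{-A}. \tag{2}$$

A *torus solution* is a function $U(t,\theta)=\sum_{\mu\in S}a_\mu e^{-itE(\mu)+i\mu\cdot\theta}$ on $\mathbb R\times\mathbb T^r$. If $S$ lies in a cube of side $N$ and $q>2+4/r$, then for some $\delta>0$,
$$\|U\|_{L^q([0,1]\times\mathbb T^r)}\lesssim(\#S/N^r)^\delta N^{\frac r2-\frac{r+2}q}\|a\|_2. \tag{3}$$
With $\delta=0$ this is [KV], by (F4) and Galilean invariance. Interpolation with $\|U\|_\infty\le(\#S)^{1/2}\|a\|_2$ gives the gain.

The next lemma says that $\zeta^\mu$ is a Gaussian beam along $\mathsf A$ (compare [Cl, Ma]), and that few flats pass near two given points.

**Lemma 2.1.** Let $\zeta=\zeta_1\cdots\zeta_r$.

(a) $1-|\zeta(x)|^2\asymp\operatorname{dist}(x,\mathsf A)^2$.

(b) The set $\mathrm{Fix}$ of $K$-fixed points of $M_0$ is finite. For some $c>0$, all $X\in\mathfrak p_0$ and all $x\in M_0$,
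$$|\{k:|(k^{-1}X)^\perp|\le w\}|\lesssim\Big(\frac w{|X|}\Big)^c,\qquad|\{k:\operatorname{dist}(kx,\mathsf A)\le w\}|\lesssim\Big(\frac w{\operatorname{dist}(x,\mathrm{Fix})}\Big)^c.$$

*Proof.* (a) The weight $\nu$ of $\zeta$ is regular. Write $\mathfrak g_{\mathbb C}=\mathfrak n\oplus(\mathfrak m+\mathfrak a)_{\mathbb C}\oplus\bar{\mathfrak n}$, where $\mathfrak m$ centralizes $\mathfrak a$ in $\mathfrak k$ and the vector fields in $\mathfrak m+\mathfrak n$ annihilate $\zeta$.

Suppose $|\zeta(go)|=1$. The functional $Y\mapsto(Y\zeta/\zeta)(go)$ is then imaginary on $\mathfrak g$. It therefore vanishes on $\bar{\mathfrak n}$ too, and equals $i\langle\nu,\cdot\rangle$. It also vanishes on $\operatorname{Ad}(g)\mathfrak k$, so $\operatorname{Ad}(g^{-1})\nu\in\mathfrak p$. Elements of $\mathfrak p$ conjugate under $G$ are conjugate under $K$ [He1, Ch. VII §8]. Hence $g\in Z_G(\nu)K$. This centralizer is connected with Lie algebra $\mathfrak m+\mathfrak a$, so $go\in\mathsf A$.

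For $X$ in a root space $\mathfrak p_\alpha$, choose $Y\in\mathfrak k$ with $X+iY\in\mathfrak n$. Since $Y$ vanishes at $o$, for $X'\in\mathfrak a^\perp$ we get
$$X'X\zeta(o)=-i(X'Y-YX')\zeta(o)=\pm\langle\nu,\alpha\rangle\langle X,X'\rangle.$$
So the normal Hessian of $|\zeta|^2$ is nondegenerate at $o$, and by invariance along all of $\mathsf A$.

(b) In a finite-dimensional space of analytic functions on the connected group $K$, the order of vanishing is bounded. Hence $|\{|\varphi|\le\epsilon\sup|\varphi|\}|\lesssim\epsilon^c$ uniformly. Apply this to $|(k^{-1}X)^\perp|^2$ and $1-|\zeta(kx)|^2$. It remains to bound their suprema from below by constant multiples of $|X|^2$ and $\operatorname{dist}(x,\mathrm{Fix})^2$.

Orbits of $K$ meet $\mathfrak a$ and $\mathsf A$ orthogonally, so an orbit contained in either is a point. Since $K$ fixes no nonzero vector of $\mathfrak p_0$, compactness gives the first bound, and hence the second near $o$. Every fixed point is $ao$ with $a\in\exp\mathfrak a$ normalizing $K$. So fixed points are isolated, and the second bound holds near each. Elsewhere it follows by compactness. ∎

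**Lemma 2.2.** For $f\in V_\mu$ and any ball $B$ of radius $\rho$, $\|f\|_{L^2(B)}\lesssim\rho^{r/2}\|f\|_2$, uniformly in $\mu$.

*Proof.* We may assume $M=M_0$ and $\rho$ small. By duality it suffices to show $\|\Pi_\mu f\|_2^2\lesssim\rho^r\|f\|_2^2$ for $f\in C_c^\infty(B)$.

The numbers $d_\mu^{-1}\|\Pi_\mu f\|_2^2$ are the spherical Fourier coefficients of the autocorrelation of $f$. This is a smooth $K$-invariant function supported within $2\rho$ of $o$. By the local Paley–Wiener theorem [OS], the coefficients equal $h(\mu+\varrho)$, where $h$ is entire and $W$-invariant, and
$$|h(\lambda)|\le C_{f,A}(1+|\lambda|)^{-A}e^{C\rho|\operatorname{Im}\lambda|}\quad\text{for all }A.$$

Put $H(\lambda)=h(\lambda)\prod_{\Sigma^+}(1+i\langle\lambda,\alpha\rangle)^{m_\alpha}$. On $\mathfrak a$ this is a Schwartz function with Fourier support in a ball of radius $O(\rho)$. Its modulus is $W$-invariant, and $|H(\mu+\varrho)|\asymp\|\Pi_\mu f\|_2^2$. Every point of $\mathfrak a$ is within $O(1)$ of $W(\Gamma+\varrho)$. The mean value theorem and Bernstein's inequality give
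$$\|H\|_1\lesssim\sum_{\lambda\in W(\Gamma+\varrho)}|H(\lambda)|+\rho\|H\|_1.$$
Thus $\|H\|_1\lesssim\|f\|_2^2$. Now use $\|H\|_\infty\lesssim\rho^r\|H\|_1$. ∎

## 3. Transference

Intersect a cube of side $O(N)$ with $\Gamma$, and cut each of its first $r_0$ coordinates into the ranges $\{0\}$ and $[2^j,2^{j+1})$. Call the pieces *boxes*. For a box $\mathcal B=\prod[j_i,j_i+l_i]$, put
$$\chi(\mu)=\prod_i\chi_0\Big(\frac{\mu_i-j_i-l_i/2}{l_i+1}\Big),$$
where $\chi_0\in C_c^\infty(-1,1)$ is real and equals $1$ on $[-\frac12,\frac12]$. Let $b$ be the lower corner of the integer support of $\chi$. This support lies in $\Gamma$, and by (F3) the numbers $\gamma_\mu=d_\mu^{1/2}/\|\zeta^\mu\|_2$ satisfy $\gamma_\mu\asymp\gamma_b$ on it.

Define $T_\mu h(x)=\gamma_\mu\int_Gh(g)\zeta^\mu(g^{-1}x)\,dg$. Schur orthogonality gives $T_\mu T_\mu^*=\Pi_\mu$. For a function $U_g(\theta)$ on $G\times\mathbb T^r$, set
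$$\mathcal TU(x)=\gamma_b\int_G\sum_\mu\chi(\mu)\widehat{U_g}(\mu)\,\zeta^\mu(g^{-1}x)\,dg.$$
Then $\|\mathcal TU\|_2\lesssim\|U\|_2$. If $f$ has spectrum in $\mathcal B$, then
$$e^{it\Delta}f=\mathcal TU(t),\qquad U_g(t,\theta)=\sum_\mu\frac{\gamma_\mu}{\gamma_b}T_\mu^*f(g)\,e^{-itE(\mu)+i\mu\cdot\theta}, \tag{4}$$
and $\|U(0)\|_2\asymp\|f\|_2$.

The polynomial $P_g(w)=\sum\chi(\mu)\widehat{U_g}(\mu)w^{\mu-b}$ has degree $O(N)$ and is $O(\|U_g\|_\infty)$ on the torus. By Bernstein's inequality and the maximum principle, its derivatives of order $j$ are $O(N^j\|U_g\|_\infty)$ on the closed unit polydisc. In particular,
$$|\mathcal TU(x)|\lesssim\gamma_b\int_G|\zeta^b(g^{-1}x)|\,\|U_g\|_\infty\,dg. \tag{5}$$

Let $\{B_j\}$ be a boundedly overlapping cover of $M$ by balls of radius $1/N$.

**Proposition 3.1.** Let $q>2+4/r$. There is $\delta>0$ such that, if the spectrum $S$ of $f$ lies in any cube of side $O(N)$,
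$$\Big\|\,\|e^{it\Delta}f\|_{L^2(B_j)}\Big\|_{L^q_t([0,1];\ell^q_j)}\lesssim(\#S/N^r)^\delta N^{-2/q}\|f\|_2.$$

*Proof.* First let $S$ lie in a box. Put $H_x(g)=P_g(\zeta_1(g^{-1}x),\dots,\zeta_r(g^{-1}x))$. Then
$$\mathcal TU(x)=(T_bH_x)(x),\qquad|\nabla_x^iH_x(g)|\lesssim N^i\|U_g\|_\infty.$$
For $x\in B_j$, Sobolev's inequality in the parameter of $H$ gives
$$|\mathcal TU(x)|^2\lesssim\sum_{i\le d}N^{d-2i}\int_{B_j}|T_b(\nabla^iH_{x'})(x)|^2\,dx'.$$
Integrate in $x$. Since $T_b$ is a contraction into $V_b$, Lemma 2.2 yields
$$\|\mathcal TU\|_{L^2(B_j)}\lesssim N^{-r/2}\|U\|_{L^2_gL^\infty_\theta}.$$
By interpolation with the $L^2$ bound, $\mathcal T:L^2_gL^q_\theta\to\ell^q_jL^2(B_j)$ has norm $O(N^{r/q-r/2})$. Now use (4), Minkowski's inequality and (3).

For general $S$, sum over boxes. This only halves $\delta$, because $\sum_{\mathcal B}(\#\mathcal B/N^r)^{\delta/2}\lesssim1$. ∎

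**Proof of Theorem 1, apart from the rank-two case of (b).** By (2), a function $u$ of frequency at most $N$ satisfies
$$\|u\|_q\lesssim N^{d/2-d/q}\big\|\|u\|_{L^2(B_j)}\big\|_{\ell^q}.$$
This proves (a), and (b) for $r\ge3$.

If $r=1$, normalized spherical functions have $L^p$ norm $\gtrsim N^{(d-1)/2-d/p}$, which excludes $p<4$. If $d\le2$ and $p<4$, the exponent in (1) is negative. So the conditions in (b) are necessary.

Finally, we deduce (c) from (1) with some $p<4$. Put $N=N_2$ and $u_j=e^{it\Delta}f_j$. Cut the spectrum of $f_1$ into cubes of side $N$, and then into shells $E(\mu)\in[lN^2,(l+1)N^2)$. As in [HTT], the products of the pieces with $u_2$ are almost orthogonal. For the cubes this follows from (F1). For the shells, insert a Schwartz weight in $t$ with compact Fourier support. Each piece $S$ satisfies
$$\#S\lesssim N^r(N/N_1+1/N).$$
Define $q>4$ by $1/p+1/q=1/2$. By (2), $\big\|\sup_{B_j}|u_2|\big\|_{\ell^p}\lesssim N^{d/p}\|u_2\|_p$. For each piece, Hölder's inequality, Proposition 3.1 and (1) give the constant
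$$(\#S/N^r)^\delta N^{-2/q}N^{d/p}N^{d/2-(d+2)/p}=(\#S/N^r)^\delta N^{d/2-1}.\qquad∎$$

## 4. Proof of Theorem 4

### 4.1. A sequence of counterexamples

Take $N$ to be an integer. A *configuration* is a finite set $Z$ of space-time points with times in $N^{-2}\mathbb Z\cap[0,1)$, in which points with equal times are $1/N$-separated. Sobolev's inequality on boxes of size $N^{-2}\times N^{-1}$ converts $L^p$ bounds for solutions into $\ell^p(Z)$ bounds. We call this *sampling*.

Normalize $\|a\|_2=1$, and assume $m\ge0$ in the sum. It suffices to find $p_0<4$ such that
$$|F|\ge N/\Lambda\text{ on }Z\quad\Longrightarrow\quad\#Z\lesssim\Lambda^{p_0}\qquad(\Lambda\ge1). \tag{6}$$
Indeed, averaging over time translations then gives $|\{|F|\ge N/\Lambda\}|\lesssim N^{-3}\Lambda^{p_0}$. Since $|F|\lesssim N$, the theorem follows for $p>p_0$.

Let $n_t$ count the points of $Z$ at time $t$. Then
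$$n_tN^2\Lambda^{-2}\lesssim N\sum_n\Big|\sum_ma_{mn}e(m^2t)\Big|^2.$$
Summing over $t$ gives $\#Z\lesssim N\Lambda^2$. Bourgain [B1] proved
$$\Big\|\sum_{0\le m\le N}a_me(m^2t)\Big\|_q\lesssim N^{1/2-2/q}\|a\|_2\qquad(q>4).$$
With sampling and Minkowski's inequality, this gives
$$\sum_tn_t^{q/2}\lesssim_q\Lambda^q\qquad(q>4). \tag{7}$$

Suppose (6) fails for every $p_0<4$. Choose examples with $\#Z\ge j\Lambda^{4-1/j}$, $j\to\infty$. By (7), $\Lambda\to\infty$.

Along this sequence, write $A\lessapprox B$ if $A\le C_\epsilon\Lambda^\epsilon B$ for every $\epsilon>0$, and $A\approx B$ if also $B\lessapprox A$. Discard points so that $\#Z\le\Lambda^4$ and $\#Z\approx\Lambda^4$. Call a subset *large* if it has $\approx\Lambda^4$ points. We pass freely to subsequences and large subsets.

By (7) and Cauchy–Schwarz, we may assume that **$Z$ has at most one point at each time**. Since $\Lambda^2\lessapprox N$, we may also assume
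$$\frac{\log\Lambda^2}{\log N}\to\vartheta\in[0,1].$$

For a kernel $\mathcal K$, let $\|\mathcal K\|_{Z'}$ be its operator norm on $\ell^2(Z')$. Suppose
$$\mathcal K(t,y)=N^{-2}\sum w_{mn}e((m^2+\beta n^2)t+ny),$$
with $w\ge0$, and $w=1$ on the support of $a$. Then $TT^*$ gives
$$\|\mathcal K(z-z')\|_{Z'}\gtrapprox\Lambda^{-2}\#Z'\qquad(Z'\subset Z). \tag{8}$$
We will contradict this.

### 4.2. The case $\vartheta<1$

Fix a small $c>0$ depending on $\vartheta$, and a dyadic $L\asymp\Lambda^{2+c}$. Then $L\le N^{1-c}$. Let $\chi\ge0$ be a smooth compactly supported function equal to $1$ on $[-1,1]$, and put
$$\kappa(t,y)=N^{-1}\sum_n\chi(n/N)e(n^2t+ny),\qquad\mathcal K(t,y)=\kappa(t,0)\kappa(\beta t,y).$$
Take a smooth $0\le\psi\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Define
$$\psi_L(t)=\sum_{\substack{Q\le L\\\text{dyadic}}}\ \sum_{Q\le q<2Q}\ \sum_{(a,q)=1}\psi\Big(\frac{N^2Q}L\Big(t-\frac aq\Big)\Big).$$
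The summands have disjoint supports. Weyl's bound [B2] states that
$$|\kappa(t,y)|\lesssim q^{-1/2}(1+N^2|t-a/q|)^{-1/2}$$
when $(a,q)=1$, $q\le N$ and $|t-a/q|\le1/(qN)$. By Dirichlet's theorem, $|\kappa|\lesssim L^{-1/2}$ wherever $\psi_L\ne1$. Applying this at every level gives
$$|\kappa(t,y)|\lesssim L^{-1/2}+\sum_{L'\le L\text{ dyadic}}L'^{-1/2}\psi_{L'}(t). \tag{9}$$

**Divisors.** Let $\omega(h)=N^{-2}(1+|h|/N^2)^{-A}$, with $A$ large depending on $c$. Call a set of integers *negligible* if its $\omega$-mass is $O(\Lambda^{-10})$. Put
$$\tau(h)=\#\{1\le q\le2L:q\mid8h^2\}.$$
For each $\epsilon>0$, the set $\{h\ne0:\tau(h)>\Lambda^\epsilon\}$ is negligible. If $\vartheta>0$, this follows from the divisor bound. If $\vartheta=0$, then for fixed $j$ the mean of $\tau^j$ over any $N^2$ consecutive integers is
$$\lessapprox\sum_{q\le(2L)^j}\frac1{\operatorname{rad}(q)}\lessapprox1,$$
and Chebyshev's inequality applies. The last bound holds because $\sum_q q^{-\epsilon}/\operatorname{rad}(q)$ converges for every $\epsilon>0$.

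**Minor arcs.** The Ramanujan sums satisfy $\sum_{Q\le q<2Q}|c_q(h)|\lesssim Q\tau(h)$. Therefore
$$|\widehat{\psi_{L'}}(h)|\lessapprox L'\tau(h)\omega(h),\qquad\widehat{\psi_{L'}}(0)\lesssim L'^2/N^2.$$
Apply the large sieve inequality to the $N^{-2}$-separated times of $Z$. Bound the zero frequency and the negligible frequencies trivially. This gives
$$\|\psi_{L'}(\beta(t-t'))\|_Z\lessapprox L'+\Lambda^4L'^2/N^2.$$
Together with (9) and $L\le N$, we obtain
$$\|(1-\psi_L)\mathcal K\|_Z\lessapprox\Lambda^4/L. \tag{10}$$

**Major arcs.** Let $G(a,q)=\sum_{m\bmod q}e(am^2/q)$ and $I(s)=\int\chi(\xi)e(s\xi^2)\,d\xi$. Since $L\le N^{1-c}$, Poisson summation gives
$$\kappa(t,0)=q^{-1}G(a,q)\,I\big(N^2(t-a/q)\big)+O(N^{-100})$$
on the arc around $a/q$. The function $I$ and all its derivatives are $O((1+|s|)^{-1/2})$. Hence, up to the same error, $\psi_L(t)\kappa(t,0)=\sum_h\mathfrak m(h)e(ht)$, where
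$$|\mathfrak m(h)|\lesssim\omega(h)\sum_Q\Big(\frac LQ\Big)^{1/2}\Big|\sum_{Q\le q<2Q}A_q(h)\Big|,\qquad A_q(h)=\sum_{\substack{a\bmod q\\(a,q)=1}}\frac{G(a,q)}qe\Big(-\frac{ah}q\Big).$$

The function $q\mapsto A_q(h)$ is multiplicative and $O(q^{1/2})$. At an odd prime $p$ it equals the Legendre symbol $(\frac hp)$. Write $q=q_1q_2$, where $q_1$ is the product of the odd primes dividing $q$ exactly once. The Gauss sum $G(a,p^j)$ depends only on $a$ modulo $p$, or modulo $8$ if $p=2$. It follows that $A_{q_2}(h)=0$ unless $q_2\mid8h^2$. Moreover,
$$\sum_{Q\le q<2Q}A_q(h)=\sum_{q_2}A_{q_2}(h)S_{Q,q_2}(h),\qquad S_{Q,q_2}(h)=\sum_{q_1}\Big(\frac h{q_1}\Big),$$
where the last sum has at most $2Q/q_2$ terms.

Since $\sum_{q_2\le2L}q_2^{-1/2}\lesssim\log L$, each $Q$ contributes $\lessapprox(LQ)^{1/2}\omega(h)$. In particular, $|\mathfrak m|\lessapprox L\omega$ everywhere.

The values $Q\le L^{1-2c}$ contribute $\lessapprox L^{1-c}\omega$. So do the terms with $q_2>L^{4c}$, provided $\tau(h)\le L^c$. So do all remaining terms, unless $h$ belongs to
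$$\mathcal E=\{h:|S_{Q,q_2}(h)|>L^{1-8c}\text{ for some }Q\text{ and some }q_2\le L^{4c}\}.$$

For a unit vector $(v_z)$, the quadratic form of $\psi_L\mathcal K$ is $\sum_h\mathfrak m(h)D(h)+o(1)$, where
$$D(h)=N^{-1}\sum_n\chi(n/N)\Big|\sum_{z=(t,y)\in Z}v_z\,e\big((h+\beta n^2)t+ny\big)\Big|^2.$$
We have $D\lesssim\Lambda^4$. Since the times are distinct, Parseval's identity gives $\sum\omega D\lesssim1$. Thus the form is
$$\lessapprox L^{1-c}+L\sum_{h\in\mathcal E\cup\{0\}}\omega(h)D(h). \tag{11}$$
We claim that the second term is also $\lessapprox L^{1-c}$. Let $S$ be one of the $\lessapprox L^{4c}$ sums defining $\mathcal E$.

*Suppose $\vartheta=0$.* Expand $S^{2j}$ and average over $N^2$ consecutive integers. Tuples of denominators with nonsquare product contribute $o(1)$. There are $\lessapprox L^j$ tuples with square product. Taking $j$ large shows that $\mathcal E\cup\{0\}$ is negligible, which proves the claim.

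*Suppose $0<\vartheta<1$.* The integers $|h|>N^{2+c}$ are negligible, so discard them. We use a large sieve argument going back to Linnik. Let $\mathcal H$ be a set of nonzero integers with $|S(h)|>L^{1-8c}$, at most one from each square class.

For distinct $h,h'\in\mathcal H$, the map $q\mapsto(\frac{hh'}q)$ on odd $q$ is a nonprincipal character modulo $4|hh'|$. Its partial sums are therefore $O(N^{4+2c})$. Put $j=\lceil8/\vartheta\rceil$ and $Y=(2L)^j\ge N^8$. By Schur's test, the Gram matrix of the vectors $((\frac hq))_{q\le Y,\ q\text{ odd}}$ has norm $O(Y)$.

Now $S(h)^j=\sum_{q\le Y}b_q(\frac hq)$ with $|b_q|\lessapprox1$. Hence
$$\#\mathcal H\cdot L^{2j(1-8c)}\lessapprox Y^2.$$
So $\mathcal E\cup\{0\}$ is covered by $\lessapprox L^{(16j+4)c}$ sets of the form $\{h_0s^2:s\ge0\}$, with $h_0\neq0$.

Fix $h_0$, and keep the restriction $|h_0s^2|\le N^{2+c}$. By the divisor bound, each residue modulo $N^2$ has $\lessapprox N^c$ representations as $h_0(s_1^2+s_2^2)$. For $\|b\|_2=1$, therefore,
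$$\sum_{z\in Z}\Big|\sum_sb_se(h_0s^2t)\Big|^2\le\Lambda^2\Big(\sum_{t\in N^{-2}\mathbb Z/\mathbb Z}\Big|\sum_sb_se(h_0s^2t)\Big|^4\Big)^{1/2}\lessapprox\Lambda^2N^{1+c}.$$
By duality, $\sum_sD(h_0s^2)\lessapprox\Lambda^2N^{1+c}$. The second term of (11) is then
$$\lessapprox L^{1+(16j+4)c}N^{\vartheta-1+c}\le L^{1-c}$$
for $c$ small. This proves the claim.

Now (8), (10) and (11) give $\Lambda^2\lessapprox\Lambda^4/L+L^{1-c}$. This is false for $L\asymp\Lambda^{2+c}$.

### 4.3. An uncertainty principle

When $\vartheta=1$, the class of squares alone can saturate (11), so a different argument is needed. The following lemma fails for a bilinear phase, as dual lattices show. Its gain comes from the variation of the Hessian. This is in the spirit of [BDy], and the use of traces is suggested by [GM].

**Lemma 4.1.** Let $\Phi(s,y)=b(a+y^2)/s$, with $P^{-1}\le a,|b|\le P$. Let $R,R'$ be axis-parallel rectangles with sides in $[\frac1{100},1]$. Assume $P^{-1}\le|s|\le P$ and $|y|\le P$ on $R-R'$. If $X\subset R$ and $X'\subset R'$ are $N^{-1/2}$-separated, then
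$$\big\|\big(e(N\Phi(z-z'))\big)_{z\in X,\,z'\in X'}\big\|\lesssim P^CN^{1-1/128}.$$

*Proof.* We suppress powers of $P$. Put $H=N^{1/8}$ and $\rho=HN^{-1/2}$. Cut $R,R'$ into cells with sides $\asymp\rho$. Each contains $O(H^2)$ points.

Let $\mathcal M$ be the matrix, and let $\mathcal M_{z,z'}$ be the block belonging to the cells that contain $z\in R$ and $z'\in R'$. The square of $\|\mathcal M\|$ is at most the sum of the squared norms of the blocks. By Cauchy–Schwarz,
$$\|\mathcal M\|\lesssim\rho^{-2}\Big(\iint\operatorname{tr}\big[(\mathcal M_{z,z'}\mathcal M_{z,z'}^*)^2\big]\,dz\,dz'\Big)^{1/4}. \tag{12}$$
The trace is a sum over points $z_1,z_2$ of one cell and $z_1',z_2'$ of the other. With $A=\Phi''$, its phase is
$$-N\langle A(z-z')(z_1-z_2),z_1'-z_2'\rangle+O(N\rho^3),\qquad N\rho^3=H^{-1}.$$

Number the points in each cell, and fix the numbers of $z_2$ and $z_2'$. The integral in (12) is then $O(H^7)$ plus $O(H^4)$ terms of the form
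$$J=\int_{R'}\sum_{v\in V_{z'}}g_{z'}(v)\,dz',\qquad g_{z'}(v)=\int_R\sum_{u\in U_z}e\big(-\langle A(z-z')u,v\rangle\big)\,dz.$$
Here $U_z$ and $V_{z'}$ are $1$-separated subsets of a disc of radius $O(H)$ about the origin.

The function $g_{z'}$ has frequencies $O(H)$. Let $\eta$ be a Schwartz function with compact Fourier support and $\eta(v/H)\ge1$ on that disc. Cauchy–Schwarz and Bernstein's inequality give
$$|J|^2\lesssim H^4\iint|g_{z'}(v)\eta(v/H)|^2\,dv\,dz'.$$
Expanding the square, we obtain
$$|J|^2\lesssim H^6\iiint\#\big\{(u,\tilde u)\in U_z\times U_{\tilde z}:|\tilde u-\gamma|\lesssim H^{-1}\big\}\,dz\,d\tilde z\,dz', \tag{13}$$
where $\gamma=A(\tilde z-z')^{-1}A(z-z')u$. The inverse is bounded because $\det A=4ab^2/s^4$.

Write $z-z'=(s,y)$ and $\tilde z-z'=(\tilde s,\tilde y)$. Direct calculation gives
$$\gamma_1=\frac{\tilde s^3}{s^3}u_1+\frac{\tilde s^3}{as}\Big(\frac{\tilde y}{\tilde s}-\frac ys\Big)\Big(u_2-\frac ysu_1\Big).$$
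Fix $z,\tilde z,u$ and the first coordinate of $z'$, and vary its second coordinate $y'$. The curve $\gamma$ has length $O(H)$, so it comes within $O(H^{-1})$ of only $O(H)$ points of $U_{\tilde z}$. The condition in (13) therefore confines $\gamma_1$ to a set of measure $O(1)$.

But $\gamma_1$ is quadratic in $y'$, with leading coefficient $\tilde s^2(\tilde s-s)u_1/(as^3)$. So the admissible $y'$ have measure
$$\lesssim\min\big(1,|(\tilde s-s)u_1|^{-1/2}\big),$$
and each admits $O(1)$ choices of $\tilde u$. Since $\sum_{u\in U_z}(1+|u_1|)^{-1/2}\lesssim H^{3/2}$, the triple integral is $O(H^{3/2})$.

Thus $|J|\lesssim H^{15/4}$, and (12) gives $\|\mathcal M\|\lesssim\rho^{-2}H^{31/16}=NH^{-1/16}$. ∎

### 4.4. The case $\vartheta=1$

Now $\#Z\approx N^2$ and $|F|\gtrapprox N^{1/2}$ on $Z$. By pigeonholing, restrict $F$ to one dyadic range $1+m\asymp N'$.

The function $F$ is the restriction to $x=0$ of a solution on $\mathbb T^2$, whose $L^4$ norm is $\lessapprox1$ by [BD]. Bernstein's inequality and sampling give
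$$N^4\lessapprox\sum_Z|F|^4\lessapprox N^3N'.$$
Hence $N'\approx N$.

**Separation.** Write $F=\sum_\square F_\square$ by cutting $(m,n)$ into squares of side $N^{1/2}$. We claim that $\|F_\square\|_4\lessapprox\|a_\square\|_2$ on every unit square.

Split $F_\square^2=\sum_\sigma G_\sigma$ according to $\sigma=m_1+m_2$. At $y$-frequency $\nu$, the time frequencies of $G_\sigma$ are $\frac12(\sigma^2+\beta\nu^2)+O(N)$. Since $\sigma\approx N$, these sets have overlap $\lessapprox1$. Also, $\sum_\sigma\|G_\sigma\|_2^2$ is the fourth power of the $L^4$ norm of the corresponding solution on $\mathbb T^2$. Inserting a Schwartz time weight, the claim follows from [BD].

The Fourier supports of the $F_\square$ lie in rectangles of size $O(N^{3/2})\times O(N^{1/2})$, again with overlap $\lessapprox1$. Tile the unit square by dual rectangles $B$. Let $\eta_B$ be adapted Schwartz bumps, with Fourier support of that same size. Sampling and orthogonality give
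$$N\,\#(Z\cap B)\lessapprox N^3\int\sum_\square|F_\square|^2\eta_B^2.$$
Since $|B|\asymp N^{-2}$, Cauchy–Schwarz and the claim imply
$$\sum_B\#(Z\cap B)^2\lessapprox N^2.$$
After passing to a large subset, $Z$ is therefore $N^{-1/2}$-separated in the coordinates $(s,y)=(Nt,y)$.

**Contradiction.** Let $P=N^\epsilon$, with $\epsilon>0$ small. Some $s$-interval of length $P$ contains a subset $Z'$ with $\gtrapprox PN$ points. Apply (8) with the weight $\chi_1(m/N')\chi(n/N)$, where $\chi_1$ is a smooth cutoff supported in $[\frac14,4]$. This gives $\|\mathcal K\|_{Z'}\gtrapprox P$. By Poisson summation,
$$\mathcal K=\sum_{j,l\in\mathbb Z}\iint\chi_1(N\xi/N')\chi(\eta)\,e\big(N[s(\xi^2+\beta\eta^2)+j\xi+(y+l)\eta]\big)\,d\xi\,d\eta.$$

The terms with $j=0$ sum to $\lessapprox(1+N|s|)^{-2}$. The times are distinct, so these terms have norm $\lessapprox1$.

For $j\ne0$, integration by parts disposes of everything except $|j|,|l|\lesssim P$ and $|s|\ge\frac1{16}$. Cut $Z'$ into $O(P)$ strips of $s$-length $\frac1{100}$. For each relevant pair of strips, stationary phase writes the $(j,l)$ term as
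$$N^{-1}a_{jl}(s,y)\,e\Big(-N\frac{\beta j^2+(y+l)^2}{4\beta s}\Big)+O(N^{-2+o(1)}).$$
Derivatives of $a_{jl}$ of any fixed order are $\lessapprox P^C$. Expand $a_{jl}$ in a Fourier series and apply Lemma 4.1. Each strip has $O(N)$ points, so the error term is harmless. We obtain
$$P\lessapprox1+P^CN^{-1/128},$$
which is false for small $\epsilon$. This proves Theorem 4. ∎

## 5. Rank two

Let $r=2$ and $d\ge3$, so that $r_0\ge1$. Suppose (1) fails for every $p<4$. Argue as in §4.1, using Theorem 1(a) to ensure $\Lambda\to\infty$. We get a sequence of solutions $u$, of norm one and frequency at most $N$, and configurations $Z$ with
$$|u|\ge N^{d/2}/\Lambda\text{ on }Z,\qquad\#Z\le\Lambda^4,\qquad\#Z\approx\Lambda^4.$$
We keep the notation of §4.1 and write $z=(t,x)$. We will show that a large subset of $Z$ lies over a very small ball of $M_0$.

**Lemma 5.1.** Let $Z'\subset Z$, and let $\Omega$ be a measure space. Let $\mathcal S$ be a linear map from functions $U_g(\theta)$ on $\Omega\times\mathbb T^2$ to functions of $x$. Assume:

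1. For each $t$, $\sum_{x:(t,x)\in Z'}|\mathcal SU(x)|^2\lessapprox\|U\|_2^2$.
2. $|\mathcal SU(x)|\lesssim N^{-1}\int_\Omega\varphi_x(g)\|U_g\|_\infty\,dg$, with $0\le\varphi_x\in L^2(\Omega)$.

Suppose the $U_g(t)$ are torus solutions of frequency $O(N)$, with $\|U(0)\|_2\lesssim1$ and $\sum_{Z'}|\mathcal SU(t)(x)|^2\gtrapprox\Lambda^2$. Then
$$\max_{z\in Z'}\sum_{z'\in Z'}\langle\varphi_x,\varphi_{x'}\rangle\gtrapprox\Lambda^4.$$

*Proof.* Let $h(g)=\|U_g(0)\|_2$. Split $U=U'+U''$, where $U'$ is the part on which $|U_g|>\sigma Nh(g)$. For $q>4$, (3) and sampling in time give
$$\sum_t\|U_g'(t)\|_2^2\le(\sigma Nh(g))^{2-q}\sum_t\|U_g(t)\|_q^q\lesssim\sigma^{2-q}h(g)^2.$$
Also $|\mathcal SU''(t)(x)|\lesssim\sigma\langle\varphi_x,h\rangle$. Assumption 1 and Schur's test now give
$$\Lambda^2\lessapprox\sigma^{2-q}+\sigma^2\max_z\sum_{z'}\langle\varphi_x,\varphi_{x'}\rangle.$$
Take $\sigma=\Lambda^{-1+\epsilon}$ and $q=4+\epsilon$. The first term can then be absorbed, and $\epsilon>0$ is arbitrary. ∎

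**Step 1: concentration at scale $N^{-1/2}$.** The frequencies with $1+\mu_i\le N\Lambda^{-3}$ for some $i\le r_0$ contribute $O(N^{d/2}\Lambda^{-3/2})$ to $u$. The others lie in $O(\log^2\Lambda)$ boxes. We take these to be full dyadic ranges in the first $r_0$ coordinates, and of length $\asymp N$ in any flat coordinate. We may therefore assume that $u$ has spectrum in one box $\mathcal B$, and that $|u|\gtrapprox N^{d/2}/\Lambda$ on $Z$.

By (2), (4) and (5), Lemma 5.1 applies with
$$\mathcal S=N^{-d/2}\mathcal T,\qquad\varphi_x(g)=N^{1-d/2}\gamma_b|\zeta^b(g^{-1}x)|.$$
Let $b_*=\min_{i\le r_0}b_i$. By (F3), $\|\varphi_x\|_2^2=N^{2-d}d_b\lesssim(1+b_*)/N$. The lemma therefore forces $b_*\approx N$. By Lemma 2.1(a) and (F3),
$$\varphi_x(g)\lesssim N^{(d-2)/4}\exp\big(-cb_*\operatorname{dist}(g^{-1}x,\mathsf A)^2\big).$$

Put $w=b_*^{-1/2}\log\Lambda$. Up to $O(\Lambda^{-1})$, the integral $\langle\varphi_o,\varphi_x\rangle$ comes from those $g$ for which both $g^{-1}o$ and $g^{-1}x$ are within $w$ of $\mathsf A$.

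The first condition has probability $O(w^{d-2})$. Given such a point $g^{-1}o$, write $g^{-1}=g_1ak$, with $g_1$ within $O(w)$ of the identity, $a\in\exp\mathfrak a$, and $k$ Haar distributed. The second condition then requires $\operatorname{dist}(kx,\mathsf A)\lesssim w$. For $x=(x_0,y)\in M_0\times T$, Lemma 2.1(b) gives
$$\langle\varphi_o,\varphi_x\rangle\lessapprox\Lambda^{-1}+\big(1+N^{1/2}\operatorname{dist}(x_0,\mathrm{Fix})\big)^{-c}.$$

These inner products are $G$-invariant. By Lemma 5.1 and pigeonholing, a large subset of $Z$ lies over a ball of radius $N^{-1/2}$ in $M_0$. After a translation, we may assume that all points have the form
$$x=\exp(X)o,\qquad X=(X_0,y),\qquad|X_0|\le N^{-1/2}.$$

**Step 2: a flat model.** Define the positive semidefinite kernel
$$\mathcal K^\flat(z,z')=N^{-2}\sum_{\mu\in\mathcal B}e^{-i(t-t')E(\mu)}\int_Ke^{i\langle k\mu,X-X'\rangle}\,dk.$$
We claim that
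$$\|\mathcal K^\flat\|_{Z'}\gtrapprox\Lambda^{-2}\#Z'\qquad(Z'\subset Z). \tag{14}$$

By $TT^*$, this holds for the kernel $\mathcal K$ of $N^{-d}e^{i(t-t')\Delta}\sum_{\mathcal B}\Pi_\mu$. By (F2),
$$\zeta^\mu(k^{-1}e^{-X'}e^Xo)=e^{i\langle k\mu,X-X'\rangle}\exp\Big(\sum_i\mu_iR_i(k,X_0,X_0')\Big),$$
where the $R_i$ are analytic in $(X_0,X_0')$ and vanish to second order at the origin.

The last factor is bounded on the complex polydisc of radius $2N^{-1/2}$. Expand it in monomials in $N^{1/2}X_0$ and $N^{1/2}X_0'$. The coefficients of degree $j$ are $O(2^{-j})$, uniformly in $k$ and $\mu$. Apply Cauchy–Schwarz in $(k,\mu)$ to each term, using $d_\mu\lesssim N^{d-2}$. This gives $\|\mathcal K\|_{Z'}\lesssim\|\mathcal K^\flat\|_{Z'}$ and proves (14).

Let $\chi$ be the cutoff of §3. On its support, $\langle\mu,\alpha\rangle\approx N$ for all $\alpha\in\Sigma^+$. Hence
$$|\nabla_k\langle k\mu,X\rangle|\asymp|[\mu,k^{-1}X]|\approx N|(k^{-1}X)^\perp|. \tag{15}$$
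Higher derivatives of the phase are $O(N|X_0|)$. Let $\Psi\in C_c^\infty(\mathfrak a^\perp)$ equal $1$ near $0$. For $|X_0|\le\rho$ and $w\le\rho$, integration by parts gives
$$\Big|\int_Ke^{i\langle k\mu,X\rangle}\big(1-\Psi((k^{-1}X)^\perp/w)\big)\,dk\Big|\lessapprox\Big(\frac\rho{Nw^2}\Big)^A \tag{16}$$
for every fixed $A$.

Take $\rho=|X_0|$ and $Nw=(N\rho)^{2/3}$, and use Lemma 2.1(b). This yields
$$|\mathcal K^\flat(z,z')|\lessapprox(1+N|X_0-X_0'|)^{-c}$$
for some $c>0$. For a large fixed $s$, partition $\mathfrak p_0$ into cubes of diameter $\Lambda^s/N$. Entries between nonadjacent cubes are $O(\Lambda^{-10})$. By positivity, blocks between adjacent cubes are controlled by the diagonal blocks. So (14) gives the following statement for this $s$:

> $(\mathrm P_s)$ Some $Z'\subset Z$, lying over a ball of radius $\Lambda^s/N$, satisfies $\|\mathcal K^\flat\|_{Z'}\gtrapprox\Lambda^2$.

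**Step 3: descent in scale.** Assume $(\mathrm P_s)$ for some $s>0$, and put $w=\Lambda^{2s/3}/N$. Choose real $\eta_1,\eta_2\in C_c^\infty(\mathfrak a^\perp)$ so that $\Psi(Y)=\int\eta_1(Y+Y')\eta_2(Y')\,dY'$ equals $1$ near $0$. On $\Omega=K\times\mathfrak a^\perp$, define
$$\mathcal S_jU(X)=N^{-1}\int_\Omega\eta_j\Big(\frac{(k^{-1}X)^\perp}w-Y\Big)\sum_\mu\chi(\mu)\widehat{U_{k,Y}}(\mu)\,e^{i\langle k\mu,X\rangle}\,dk\,dY.$$

Let $\mathcal A_j$ send data $U(0)$ with spectrum in $\mathcal B$ to $(\mathcal S_jU(t)(X))_{z\in Z'}$. By (16), the entries of $\mathcal A_1\mathcal A_2^*-\mathcal K^\flat$ are $O(\Lambda^{-10})$. So $\|\mathcal A_j\|^2\gtrapprox\Lambda^2$ for some $j$.

We check the hypotheses of Lemma 5.1 for $\mathcal S_j$. The second holds with $\varphi_X=|\eta_j((k^{-1}X)^\perp/w-Y)|$. For the first, the kernel of $\mathcal S_j\mathcal S_j^*$ at a difference $X$ is
$$\int_K\Big(N^{-2}\sum_\mu\chi(\mu)^2e^{i\langle k\mu,X\rangle}\Big)\Psi_j\big((k^{-1}X)^\perp/w\big)\,dk,$$
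where $\Psi_j\in C_c^\infty$. Here we take the shortest representative of the flat coordinate of $X$.

Split the integral smoothly into two regions. Where $|(k^{-1}X)^\perp|\le|X|/2$, sum by parts in $\mu$. Where $|(k^{-1}X)^\perp|\ge|X|/4$, the support of $\Psi_j$ forces $|X|\lesssim w$. The amplitude then has bounded derivatives, and we integrate by parts using (15). Both parts are $\lessapprox(1+N|X|)^{-d-1}$, so Schur's test gives the first hypothesis.

By Lemma 2.1(b), $\langle\varphi_X,\varphi_{X'}\rangle\lesssim(1+|X_0-X_0'|/w)^{-c}$. Lemma 5.1 now shows that a large subset of $Z$ lies over a ball of radius $w$. By (14), $(\mathrm P_{2s/3})$ holds.

**Step 4: conclusion.** Fix any $s>0$. After finitely many repetitions of Step 3, a large subset $Z'$ lies over a ball of radius $\Lambda^s/N$.

Fix $x_0\in M_0$. By (F3) and (F4), up to a phase and a rescaling of variables, $u(t,x_0,y)$ is a sum as in Theorem 4, with $\|a\|_2\lesssim N^{(d-2)/2}$. When $r_1=0$ it is the restriction of such a sum to $y=0$, and we also use Bernstein's inequality. So for a fixed $p<4$,
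$$\|u(\cdot,x_0,\cdot)\|_{L^p([0,1]\times T)}\lesssim N^{d/2-(2+r_1)/p}.$$
The same bound holds after applying $N^{-2}\partial_t$ and $N^{-1}Y$, $Y\in\mathfrak g$, since these operators preserve each $V_\mu$. Integrating over the doubled ball and sampling gives
$$\Lambda^{4-p}\lessapprox N^{-pd/2}\sum_{Z'}|u|^p\lesssim\Lambda^{sd}.$$
This is false for $s<(4-p)/d$. Theorem 1 is proved. ∎

## 6. The nonlinear equation

Assume $r\ge2$ and $d\ge3$, and write $\mathsf F(u)=\pm|u|^{2\ell}u$. Let $P_N$ be smooth Littlewood–Paley projections. We use the spaces of [HHK, H]:
$$\|u\|_{X^s}^2=\sum_NN^{2s}\|P_Nu\|_{U^2_\Delta}^2,\qquad\|u\|_{Y^s}^2=\sum_NN^{2s}\|P_Nu\|_{V^2_\Delta}^2,$$
restricted to an interval $I$ with $|I|\le1$. Let $\|f\|_{\mathcal N^s}$ be the $X^s$ norm of the Duhamel integral of $f$. We recall that $X^s\subset Y^s\subset L^\infty H^s$, that $V^2\subset U^p$ for $p>2$, and that
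$$\|f\|_{\mathcal N^s}\lesssim\sup_{\|v\|_{Y^{-s}}\le1}\Big|\iint f\bar v\Big|\lesssim\|f\|_{L^1H^s}.$$

In particular, (1) extends to $V^2_\Delta$. Put $X=X^{s_c}$, $m=2\ell+2$ and $\varkappa=\frac{d+2}m-\frac1\ell$. Then
$$\|u\|_{S(I)}:=\Big(\sum_NN^{m\varkappa}\|P_Nu\|_{L^m(I\times M)}^m\Big)^{1/m}\lesssim\|u\|_X.$$

### 6.1. Local theory

**Lemma 6.1.** Let $s\ge s_c$, $\|u_j\|_X\le1$ and $\|u_j\|_{X^s}\le B$. Then $\|u_1\cdots u_{2\ell+1}\|_{\mathcal N^s}\lesssim B$. For every $\epsilon>0$ there are $R,\tau>0$ such that, when $|I|\le\tau$,
$$B^{-1}\|u_1\cdots u_{2\ell+1}\|_{\mathcal N^s}\le\epsilon+C_R\sup_{R^{-1}\le N/N'\le R}N^{2\varkappa}\|P_Nu_1\,P_{N'}u_2\|_{L^{m/2}}\le\epsilon+C_R'\|u_1\|_S.$$
Any of the factors may be conjugated.

*Proof.* Theorem 1(c) extends to $U^2_\Delta\times U^2_\Delta$ by atomic decomposition. On $U^4_\Delta\times U^4_\Delta$, the $L^4$ estimate or Bernstein's inequality gives the constant $N_2^{d/2-1}\min(N_1/N_2,N_2)^C$. Logarithmic interpolation [HHK, H] then gives Theorem 1(c) on $V^2_\Delta\times V^2_\Delta$, with a smaller $\delta$. Combining this with Hölder's inequality in time, for $N\ge N'$ we get
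$$\|P_Nu\,P_{N'}v\|_{L^2(I\times M)}\lesssim g(N,N')N'^{d/2-1}\|P_Nu\|_{V^2_\Delta}\|P_{N'}v\|_{V^2_\Delta},$$
where $g(N,N')=\min(N'/N+1/N',\,|I|^{1/2}N')^\delta$. Note that
$$\sum_{N'\le N/R}g(N,N')\lesssim R^{-\delta}+|I|^{\delta/4}\qquad(R\ge1). \tag{17}$$
Set $g(N,N')=1$ for $N<N'$.

Test the product against $u_0\in Y^{-s}$ and decompose dyadically. Temporarily order the inputs so that $N_1\ge\dots\ge N_{2\ell+1}$. By (F1), $N_0\lesssim N_1$, and $N_0\asymp N_1$ unless $N_2\asymp N_1$. Pair $u_1$ with $u_3$ and $u_0$ with $u_2$, and put the other factors in $L^\infty$. Each term is
$$\lesssim\Big(\frac{N_0}{N_1}\Big)^sg(N_1,N_3)\,g(N_0,N_2)\prod_{j\ge4}\Big(\frac{N_j}{\sqrt{N_2N_3}}\Big)^{1/\ell}\prod_{j\ge0}c_j(N_j).$$
Here the $c_j\in\ell^2$ are the dyadic components of the norms in $Y^{-s}$ for $j=0$, in $Y^s$ for $j=1$, and in $Y^{s_c}$ otherwise.

Sum over $N_2,\dots,N_{2\ell+1}$ using (17), and then apply Schur's test in $N_0,N_1$. This proves the first bound. It also shows that the terms with $N_{2\ell+1}<N_1/R$ total $O(B(R^{-c}+|I|^c))$ for some $c>0$.

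In the remaining terms all input frequencies are comparable. Return to the original labels. Put $P_{N_1}u_1\,P_{N_2}u_2$ in $L^{m/2}$ and every other factor in $L^m$, measuring $u_3$ in $X^s$. Since $m\varkappa=2s_c$, the powers of the frequencies reduce to a positive power of $N_0/N_3$. Schur's test in $N_0,N_3$ finishes the proof. ∎

**Stability.** For each $A$ there are $\tau,\epsilon_0,C>0$ with the following property. Suppose $|I|\le\tau$, and $\tilde u\in C_tH^{s_c}$ solves (NLS) with error $f$, where $\|\tilde u\|_{X(I)}\le A$. If
$$\epsilon=\|u_0-\tilde u(t_0)\|_{H^{s_c}}+\|f\|_{\mathcal N^{s_c}}\le\epsilon_0,$$
then a solution with $u(t_0)=u_0$ exists on $I$, and $\|u-\tilde u\|_X\le C\epsilon$.

To see this, cut $I$ into $O_A(1)$ intervals on which $\|\tilde u\|_S$ is small. Every monomial of $\mathsf F(\tilde u+w)-\mathsf F(\tilde u)$ either contains $\tilde u$ or has degree $2\ell+1$ in $w$. By Lemma 6.1, the equation for $w$ is a contraction on a small ball, on each interval in turn.

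**Proof of Theorem 2.** Apply stability to $\tilde u=e^{it\Delta}u_0$. By Lemma 6.1, its error is small whenever $|I|$ and $\|\tilde u\|_{S(I)}$ are small in terms of $\|u_0\|_{H^{s_c}}$. This gives existence, with $u$ close to $\tilde u$ in $X(I)$. Stability also gives Lipschitz dependence.

For uniqueness, apply Lemma 6.1 to the difference of two solutions on short intervals. For $s>s_c$, the same lemma bounds the iterates and their differences in $X^s$, on intervals that do not depend on the size of the $H^s$ norm. ∎

### 6.2. Proof of Theorem 3

We use induction on energy [B3] and Euclidean profiles, following the strategy of [IP, PTW]. Now $s_c=1$, $1/\ell=(d-2)/2$ and $m=2d/(d-2)$.

We need the Euclidean theorem [CKSTT, RV]. For every $\phi\in\dot H^1(\mathbb R^d)$, the defocusing solution $v$ is global and has finite $\dot H^1$ Strichartz norms. It scatters to free waves $e^{it\Delta}\phi_\pm$. By Hölder's inequality, $\mathsf F(v)\in L^1\dot H^1$.

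By approximation with smooth solutions, the quantity
$$\mathcal L(u)=\int_M\tfrac12|u|^2+\tfrac12|\nabla u|^2+\tfrac1m|u|^m$$
is conserved. Let $L_*$ be the supremum of those $L$ for which there are $\tau,C$ such that every solution with $\mathcal L\le L$ satisfies $\|u\|_{X(I)}\le C$ whenever $|I|\le\tau$. The local theory gives $L_*>0$. Solutions with $\mathcal L<L_*$ are global, because a bounded $X$ norm gives an $H^1$ limit at any finite endpoint.

Suppose $L_*<\infty$. Then there are solutions $u_n$ on intervals $I_n$ with
$$|I_n|\to0,\qquad\limsup\mathcal L(u_n)\le L_*,\qquad\|u_n\|_{X(I_n)}\to\infty.$$

**Step 1: extracting a profile.** Interpolate between $L^\infty$ and (1) with $p<4$, and use Bernstein's inequality at low frequencies. For some $\theta>0$ and every $N_0$,
$$\|u\|_{S(I)}\lesssim(N_0^2|I|)^{1/m}\|u\|_X+\|u\|_X^{1-\theta}\Big(\sup_{N\ge N_0}N^{-1/\ell}\|P_Nu\|_{L^\infty(I\times M)}\Big)^\theta. \tag{18}$$
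Take $N_0=|I_n|^{-1/4}$. If the supremum for $u_n$ tended to zero, Lemma 6.1 and a continuity argument would bound $\|u_n\|_{X(I_n)}$. After translations and passage to a subsequence, we therefore have $0\in I_n$ and
$$|P_{N_n}u_n(0,o)|\gtrsim N_n^{1/\ell},\qquad N_n\to\infty.$$

For a function $u$ on $\mathbb R\times M$, write $u^{(n)}(t,x)=N_n^{-1/\ell}u(N_n^{-2}t,\exp_o(x/N_n))$. Along a subsequence, $u_n^{(n)}(0)$ converges weakly in $H^1_{\rm loc}$ to some $\phi\in\dot H^1(\mathbb R^d)$. By (2) and Rellich's theorem, $\phi\ne0$.

Fix a cutoff $\eta$ equal to $1$ near $0$, and set
$$R_n\phi(\exp_ox)=\eta(N_n^{1/2}x)N_n^{1/\ell}\phi(N_nx).$$
The maps $R_n:\dot H^1(\mathbb R^d)\to H^1(M)$ are uniformly bounded. Weak convergence and the Brezis–Lieb lemma give
$$\mathcal L(u_n(0)-R_n\phi)=\mathcal L(u_n)-\int_{\mathbb R^d}\big(\tfrac12|\nabla\phi|^2+\tfrac1m|\phi|^m\big)+o(1).$$
Hence the solutions $w_n$ with data $u_n(0)-R_n\phi$ are bounded in $X$ on a fixed interval around $0$.

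**Step 2: the remainder vanishes at the scale of the profile.** The functions $w_n^{(n)}$ are bounded in $L^\infty H^1_{\rm loc}$, and their time derivatives are bounded in $L^\infty H^{-1}_{\rm loc}$. So they are precompact in $C([-T,T];L^2_{\rm loc})$ for each $T$.

Any limit $w\in L^\infty\dot H^1$ solves the Euclidean equation with zero data. By (1) and Littlewood–Paley theory, $X\subset L^{\ell(d+2)}_{t,x}$. This norm is scale-invariant, so $w\in L^{\ell(d+2)}_{t,x}$.

Since $\mathsf F(w)\in L^\infty L^{2d/(d+2)}$, the endpoint Strichartz estimate [KT] puts $w$ in $L^{2+4/d}_{t,x}$ locally in time. On an interval starting where $w$ vanishes,
$$\|w\|_{2+4/d}\lesssim\|w\|_{\ell(d+2)}^{2\ell}\|w\|_{2+4/d}.$$
Thus $w=0$, and $w_n^{(n)}\to0$ in $C([-T,T];L^2_{\rm loc})$.

**Step 3: evolving the profile.** Let $v_n$ be the solution with data $R_n\phi$, and put
$$I_n'=\{|t|\le|I_n|+N_n^{-1}\},\qquad J_n=\{|t|\le TN_n^{-2}\}.$$
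On $[-T,T]$, approximate the Euclidean solution $v$ by a smooth, spatially compactly supported $v'$ in the norm
$$\|v(0)\|_{\dot H^1}+\|(i\partial_t+\Delta)v\|_{L^1\dot H^1}.$$
By the Euclidean Strichartz estimates, $\mathsf F(v')$ then approximates $\mathsf F(v)$ in $L^1\dot H^1$.

The rescaled metrics converge smoothly to the Euclidean metric. So, for large $n$, $v_n'(t)=R_nv'(N_n^2t)$ is bounded in $X(J_n)$ independently of $T$, and solves (NLS) with small $L^1H^1$ error. By stability, $v_n$ exists on $J_n$, and $\limsup_n\|v_n-v_n'\|_{X(J_n)}$ is as small as we wish.

The same approximation applies to the linear equation. Euclidean scattering therefore gives
$$\lim_{T\to\infty}\limsup_n\big\|v_n(\pm TN_n^{-2})-e^{\pm iTN_n^{-2}\Delta}R_n\phi_\pm\big\|_{H^1}=0. \tag{19}$$

We next claim that, for every $\varphi\in\dot H^1$,
$$\lim_{T\to\infty}\limsup_n\|e^{it\Delta}R_n\varphi\|_{S(I_n'\setminus J_n)}=0. \tag{20}$$
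By density, assume $\varphi\in C_c^\infty$. By (18), it suffices to control $N^{-1/\ell}\|P_Ne^{it\Delta}R_n\varphi\|_\infty$. Bernstein's inequality bounds this by $O(\min(N/N_n,N_n/N))$, so only $N\asymp N_n$ matters.

Write the kernel of $P_Ne^{it\Delta}$ using (F2). Apply partial summation and van der Corput's second derivative test in $\mu_1$. The kernel is
$$O\big(N^d(|t|^{1/2}+(N^2|t|)^{-1/2})\big).$$
Since $\|R_n\varphi\|_1\lesssim N_n^{1/\ell-d}$, this proves (20).

By (19), (20) and the local theory, $v_n$ extends to $I_n'$, is bounded in $X(I_n')$, and satisfies
$$\lim_{T\to\infty}\limsup_n\|v_n\|_{S(I_n'\setminus J_n)}=0. \tag{21}$$

**Step 4: superposition.** We claim that
$$\mathsf F(v_n+w_n)-\mathsf F(v_n)-\mathsf F(w_n)\to0\quad\text{in }\mathcal N^1(I_n').$$
Up to conjugation, each monomial contains a factor $v_n$ and a factor $w_n$. On $I_n'\setminus J_n$ it is small for large $T$, by (21) and Lemma 6.1.

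On $J_n$, replace that factor $v_n$ by $v_n'$, at an arbitrarily small cost. By Lemma 6.1 it remains to show that, for fixed $R$,
$$\sup_{R^{-1}\le N/N'\le R}N^{2\varkappa}\|P_Nv_n'\,P_{N'}w_n\|_{L^{m/2}(J_n\times M)}\to0.$$
The expression is $O(\min(N/N_n,N_n/N))$, so again only $N\asymp N_n$ matters. In the rescaled variables, (2) shows that $P_Nv_n'$ is uniformly bounded and rapidly decaying. By (2) and Step 2, $P_{N'}w_n$ is bounded and tends to zero locally uniformly. This proves the claim.

Thus $v_n+w_n$ is bounded in $X(I_n')$, has the same data as $u_n$, and solves (NLS) with error tending to zero. Stability bounds $\|u_n\|_{X(I_n)}$, a contradiction. Hence $L_*=\infty$. ∎

## References

[B1] J. Bourgain, On $\Lambda(p)$-subsets of squares, *Israel J. Math.* 67 (1989).

[B2] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *GAFA* 3 (1993).

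[B3] J. Bourgain, Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case, *J. Amer. Math. Soc.* 12 (1999).

[BD] J. Bourgain, C. Demeter, The proof of the $\ell^2$ decoupling conjecture, *Ann. of Math.* 182 (2015).

[BDy] J. Bourgain, S. Dyatlov, Fourier dimension and spectral gaps for hyperbolic surfaces, *GAFA* 27 (2017).

[BGT1] N. Burq, P. Gérard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds, *Amer. J. Math.* 126 (2004).

[BGT2] N. Burq, P. Gérard, N. Tzvetkov, Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schrödinger equations, *Ann. Sci. ENS* 38 (2005).

[Cl] J.-L. Clerc, Fonctions sphériques des espaces symétriques compacts, *Trans. AMS* 306 (1988).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$, *Ann. of Math.* 167 (2008).

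[DZZ] Y. Deng, Y. Zhang, Z. Zhao, Sharp bilinear eigenfunction estimate, anisotropic Strichartz estimate, and energy-critical NLS, arXiv:2509.09565.

[GM] L. Guth, J. Maynard, New large value estimates for Dirichlet polynomials, arXiv:2405.20552.

[HHK] M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, *Ann. IHP C* 26 (2009).

[He1] S. Helgason, *Differential Geometry, Lie Groups, and Symmetric Spaces*, AMS, 2001.

[He2] S. Helgason, *Groups and Geometric Analysis*, AMS, 2000.

[H] S. Herr, The quintic nonlinear Schrödinger equation on three-dimensional Zoll manifolds, *Amer. J. Math.* 135 (2013).

[HS] S. Herr, N. Strunk, The energy-critical nonlinear Schrödinger equation on a product of spheres, *Math. Res. Lett.* 22 (2015).

[HTT] S. Herr, D. Tataru, N. Tzvetkov, Global well-posedness of the energy-critical nonlinear Schrödinger equation with small initial data in $H^1(\mathbb T^3)$, *Duke Math. J.* 159 (2011).

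[HuS] X. Huang, C. Sogge, Strichartz estimates for the Schrödinger equation on Zoll manifolds, arXiv:2505.00884.

[IP] A. Ionescu, B. Pausader, The energy-critical defocusing NLS on $\mathbb T^3$, *Duke Math. J.* 161 (2012).

[KT] M. Keel, T. Tao, Endpoint Strichartz estimates, *Amer. J. Math.* 120 (1998).

[KV] R. Killip, M. Vişan, Scale invariant Strichartz estimates on tori and applications, *Math. Res. Lett.* 23 (2016).

[Ma] S. Marshall, $L^p$ norms of higher rank eigenfunctions and bounds for spherical functions, arXiv:1106.0534.

[OS] G. Ólafsson, H. Schlichtkrull, A local Paley–Wiener theorem for compact symmetric spaces, *Adv. Math.* 218 (2008).

[PTW] B. Pausader, N. Tzvetkov, X. Wang, Global regularity for the energy-critical NLS on $\mathbb S^3$, *Ann. IHP C* 31 (2014).

[RV] E. Ryckman, M. Vişan, Global well-posedness and scattering for the defocusing energy-critical nonlinear Schrödinger equation in $\mathbb R^{1+4}$, *Amer. J. Math.* 129 (2007).

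[Y] H. Yue, Global well-posedness for the energy-critical focusing nonlinear Schrödinger equation on $\mathbb T^4$, *J. Differential Equations* 280 (2021).

[Z1] Y. Zhang, Schrödinger equations on compact globally symmetric spaces, arXiv:2005.00429.

[Z2] Y. Zhang, Local well-posedness for nonlinear Schrödinger equations on compact product manifolds, arXiv:2503.09442.
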